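\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{block}[thm]{}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hu}{\mathcal{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\alt}{alt}

\begin{document}
\title{\bf Theta determinants and moduli spaces of abelian threefolds of type $(1,1,p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $p\geq 11$ be a prime. We prove that the moduli spaces $\A_3(1,1,p)$ and $\A_3(1,p,p)$ are unirational if and only if $p=11$ or $13$. For $p\geq17$ they have nonnegative Kodaira dimension, and they are of general type with at most nine exceptions. The moduli space with canonical level structure is rational for $p=11,13$ and of general type for every $p\geq17$. For $p=13$ it is birational to the Lagrangian Grassmannian $LG(3,6)$.
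\end{abstract}

\section*{Introduction}
For abelian surfaces of type $(1,p)$, $p$ prime, one knows where unirationality of the moduli space stops. Gross and Popescu showed that for $p=11$ the moduli space with level structure is birational to Klein's cubic \cite{GP}, and Gritsenko constructed canonical forms on $\A_2(1,p)$ for $p\geq13$ \cite{Gr}. In high dimension the polarization plays no role: $\A_g(D)$ is of general type for $g\geq16$ by Tai \cite{Ta2} and for $g=12$ by Horinaga and Maeda \cite{HM}.

For threefolds, Kanev used Prym varieties of coverings of elliptic curves to prove that $\A_3(1,1,d)$ and $\A_3(1,d,d)$ are unirational for $d=2,3$ \cite{K1} and $d=4$ \cite{K2}. The two spaces are isomorphic by a theorem of Birkenhake and Lange \cite{BL}. Bauer and Catanese proved the rationality of a finite cover of $\A_3(1,1,3)$ \cite{BC}. Schellhammer obtained varieties of general type by adding a sufficiently large full level structure \cite{Sch}.

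We settle the question of unirationality for all primes $p\geq11$. Let $X_p$ be the moduli space of abelian threefolds of type $(1,1,p)$ with canonical level structure. We prove that \emph{$X_{11}$ and $X_{13}$ are rational and $X_p$ is of general type for $p\geq17$} (Theorem~\ref{main1}). Without level structure we prove that \emph{$\A_3(1,1,p)$ is unirational for $p=11,13$, is not uniruled for any $p\geq17$, and is of general type for all $p\geq17$ outside the set}
\[
\Sigma=\{23,31,37,43,47,67,73,97,103\}
\]
(Theorem~\ref{main2}). We do not determine the exact Kodaira dimension for $p\in\Sigma$. We do not consider $p=5,7$ or composite degrees.

The idea is the following. The sections of the square of the polarization form an $8\times p$ matrix of theta functions. At the origin this matrix has $(p+1)/2$ distinct columns. If $p\geq17$, its $8\times8$ minors are canonical forms on $X_p$. If $p\leq13$ it has a left kernel, and the derivatives of the sections in this kernel define a map to a Grassmannian. A nine-term relation among the minors, of the same nature as Riemann's theta relations, shows that the fibers of this map are linear.

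Several ideas are borrowed. Mapping a moduli space to a Grassmannian by a matrix of theta constants follows \cite{GP}. The extension of pluricanonical forms rests on the method of Freitag \cite{Fr} and Tai \cite{Ta1}. Multiplication by a cusp form of small weight is used as in \cite{GS}. Cusp forms of degree three attached to quaternion algebras, and paramodular theta series, come from the work of B\"ocherer and Schulze-Pillot \cite{BS1,BS2}.

Section~\ref{s1} contains the nine-term relation. In Section~\ref{s2} we reduce the reconstruction of an abelian threefold to linear algebra, which is carried out in Sections~\ref{s3} and~\ref{s4}. In Section~\ref{s5} we construct pluricanonical forms. The main theorems are deduced in Section~\ref{s6}.

\medskip\noindent
{\bf Notation and conventions.} The base field is $\C$, and $p\geq11$ is a prime. We put $\e(t)=e^{2\pi it}$, $\zeta=\e(1/p)$ and $G=SL_2(\F_p)$. A \emph{class} in $\F_p$ is an element of $\F_p/\pm1$. Factors $2\pi i$ arising from differentiation are omitted. Kodaira dimensions refer to smooth projective models.

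\medskip\noindent
{\bf Contents.} 1.~Theta functions of second order, 2.~Deformations of the theta matrix, 3.~Polarizations of type $(1,1,13)$, 4.~Polarizations of type $(1,1,11)$, 5.~Pluricanonical forms, 6.~Unirationality and Kodaira dimension.

\section{Theta functions of second order}\label{s1}

\begin{block}\label{setup}
Let $M$ be a lattice of rank 3 and let $\chi:M\to\F_p$ be an epimorphism with kernel $M_0$. Put $T=Hom(M,\C)$. We view $\tau\in\mathfrak H_3$ as a symmetric form on $M$ and write $\tau(k)=\tau(k,k)$. The torus $A=T/(M^*+\tau M_0)$ has a polarization $L$ of type $(1,1,p)$.

Let $\Gamma$ be the symplectic group of $\Lambda=M^*\oplus M_0$. It is transitive on the maximal isotropic sublattices of $\Lambda$. Its action on the kernel $K(L)$ of the polarization gives an epimorphism $\Gamma\to G$, with kernel $\Gamma^{lev}$. One has $\A_3(1,1,p)=\Gamma\backslash\mathfrak H_3$ and $X_p=\Gamma^{lev}\backslash\mathfrak H_3$. Meromorphic functions on these spaces are rational.

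A basis of $H^0(A,L^2)$ is given by
\[
\Theta_{\sigma,j}(z)=\sum_{k\in\sigma,\ \chi(k)=j}\e\bigl(\tau(k)/4+z(k)\bigr),\qquad \sigma\in M/2M,\quad j\in\F_p.
\]
The columns of this matrix are maps $\Theta_j:T\to V=\C^8$, with $\Theta_{-j}(-z)=\Theta_j(z)$. We put $e_j=\Theta_j(0)$. We also regard $\Theta$ as one map $\F_p\times T\to V$, and denote by $\Delta(v_1,\dots,v_8)$ the determinant of its values at eight points.
\end{block}

\begin{block}\label{transf}
We recall the theta transformation formula (cf.\ \cite{LB}, Ch.~6 and~8). An element of $\Gamma$ acts linearly on $z$ and multiplies $\Theta$ by the automorphy factor of weight $1/2$ and by the exponential of a quadratic form in $z$. It acts on the rows by a constant matrix, and on the columns through the Weil representation of $G$ on $W=\C^{\F_p}$. The action on the rows contributes no character to $\Delta$, since $Sp_6(\Z_2)$ is perfect.

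Up to scalars, the Weil representation is generated by the Fourier transform, the multiplications by $\zeta^{cj^2}$ and the substitutions $j\mapsto cj$. We call its action a \emph{change of frame}. A property of $\Theta$ at the general point of $X_p$ holds there in every frame.

If $\tau=\tau_0+itQ$ with $Q>0$ and $t\to\infty$, then after rescaling the rows only the shortest vectors of each $\sigma$ survive. For $M=\Z^3$, $\tau=it|k|^2$ and $\chi(k)=ak_1+bk_2+ck_3$ we call the result the \emph{cubical limit of type $(a,b,c)$}. Its terms are those with $k\in\{0,\pm1\}^3$.
\end{block}

\begin{pro}\label{nine}
Let $t_0,\dots,t_8\in\F_p\times T$ have sum zero, and put $\pi_lt=(2t_i+t_l)_{i\neq l}$. Then
\begin{equation}\label{e9}
\sum_{l=0}^8(-1)^l\Delta(\pi_lt)=0.
\end{equation}
\end{pro}
\begin{proof}
For $k\in(M\ot\mathbb Q)^8$ let $\varepsilon(k)$ be the sign with which the entries of $k$ run through $M/2M$. We put $\varepsilon(k)=0$ if they are not a system of representatives. The Fourier expansion of $\Delta$ is a sum over $k$ with coefficients $\varepsilon(k)$.

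If $k=\pi_8t$, then $\pi_lt$ has the entries $k_i+c_l$ for $i\neq l$, followed by $k_l-c_l$, where $c_l=k_l/2-\frac14\sum k_i$. These substitutions belong to $O_8(\Z[1/2])$. Hence it suffices to prove that $\sum(-1)^l\varepsilon(\pi_lt)=0$ for $t_i\in M\ot\mathbb Q$ with sum zero.

This sum is alternating in the $t_i$, so we may assume $\varepsilon(k)\neq0$. Then $\sum k_i\in2M$, and there is exactly one $l<8$ with $c_l\in M$. Translations of $M/2M$ are even permutations. Therefore $\varepsilon(\pi_lt)=(-1)^{7-l}\varepsilon(k)$, and the two nonzero terms cancel.
\end{proof}

\section{Deformations of the theta matrix}\label{s2}

In this section $p=2n+1$ is 11 or 13.

\begin{block}\label{normal}
At a general point of $X_p$ the vectors $e_0,\dots,e_n$ are independent, as we shall see in Lemmas~\ref{deg13} and~\ref{deg11}. Choose a complement $U$ of their span in $V$. It has dimension $7-n$. Write
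\[
\Theta=\sum_{k\geq0}\Theta^{(k)},\qquad \Theta_j^{(0)}=e_j+\ell_j,\qquad \Theta^{(k)}_j=\sum_{i=0}^n\phi_{ij}e_i+\psi_j\quad(k\geq1).
\]
Here $\ell_j:T\to U$ is linear, the $\phi_{ij}$ are forms of degree $k$ on $T$, and $\psi_j$ is a $U$-valued form of degree $k+1$. The first index of $\phi_{ij}$ is a class. Let $W^+\subset W$ be the even functions and $\delta_i$ the characteristic function of the class $i$. We view $\phi$ as the map $W^+\to W\ot S^kT^*$, $\delta_i\mapsto(\phi_{ij})_j$. This is compatible with changes of frame.

Rescaling $T$ and $U$ simultaneously fixes $\ell$ and multiplies $\Theta^{(k)}$ by $c^k$. Hence $\Theta^{(0)}$ satisfies \eqref{e9}. Let $\T_k=\T_k(\ell)$ be the vector space of all pairs $(\phi,\psi)$ of the above degrees and parity such that $\Theta^{(0)}+\epsilon(\phi,\psi)$ satisfies \eqref{e9} modulo $\epsilon^2$ in every frame. Comparing lowest powers of $c$ we obtain two facts. First, $\Theta^{(1)}\in\T_1$. Second, if two theta matrices with the same $\ell$ first differ in degree $k$, then their difference in this degree lies in $\T_k$.

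We call the following elements \emph{trivial}. In degree 1 they are $\phi_{ij}=\lambda_i\circ\ell_j$, $\psi=0$, with $\lambda_i\in U^*$; these come from changing $U$. In degree 2 they are the products of $\Theta^{(0)}$ with a quadratic form. In other degrees only 0 is trivial.

Suppose that the $\F_p$-components of eight points omit the class $i$. Then the $e_i$-row of $\Theta^{(0)}$ vanishes at these points. So the coefficient of $\epsilon$ in $\Delta$ is obtained by substituting $\phi_{ij}$ for this row, and it is zero if two classes are omitted.
\end{block}

\begin{lem}\label{scalar}
An endomorphism of $W^+$ having all the vectors $g\delta_0$, $g\in G$, as eigenvectors is a scalar.
\end{lem}
\begin{proof}
These vectors span $W^+$, since they include multiples of all the $\zeta^{cj^2}$. The group $G$ permutes transitively the common eigenspaces of all such endomorphisms. There are fewer than $p$ of them, and $G$ is generated by elements of order $p$. So there is only one.
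\end{proof}

\begin{lem}\label{diag}
Suppose that $\ell_j$ is surjective for all $j\ne0$. An element of $\T_k$ is trivial in each of the following cases.

{\rm(a)} $\phi=f\cdot id$ for some $f\in S^kT^*$.

{\rm(b)} $p=11$, $k=1$, and $\phi_{ij}=0$ for $j\neq\pm i$.
\end{lem}
\begin{proof}
Changing the meaning of $\psi$, write the deformation as $(1+\epsilon f_j)(\Theta^{(0)}_j+\epsilon\psi_j)$. We use \eqref{e9} with $\F_p$-components
\begin{align*}
&(0,0,1,1,2,3,4,-5,-6)&&\text{if }p=13,\\
&(0,0,-3,-3,5,5,1,2,4),\quad(0,0,3,3,5,5,1,-2,-4)&&\text{if }p=11.
\end{align*}
The terms with $l\geq2$ omit a class and vanish. The terms $l=0,1$ have the same components $(0,v_1,\dots,v_7)$. The repeated entries are $a=2$ if $p=13$, and $a=\pm5$, $b=-1$ if $p=11$. Take the part of the relation which is linear in the differences $\alpha,\beta$ of the arguments at the repeated entries. It says that
\begin{equation}\label{even}
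B\sum_{i=1}^7f_{v_i}(y_i+w)+B'\quad\text{is an even function of }w,
\end{equation}
whenever $\sum y_i=0$ and the $y_i$ agree at repeated entries. For $p=13$ we have put $B=\ell_a\alpha$ and $B'=d\psi_a(y_a+w)\alpha$. For $p=11$ we have put $B=\ell_a\alpha\wedge\ell_b\beta$ and
\[
B'=d\psi_a(y_a+w)\alpha\wedge\ell_b\beta+\ell_a\alpha\wedge d\psi_b(y_b+w)\beta .
\]

(b) Let $h,h'$ be the linear forms $\sum f_{v_i}$ for the two choices of components, and let $H_j$ be the Hessian of $\psi_j$. Since $\ell_j$ is odd and $H_j$ is even in $j$, the two relations give
\[
2H_5(w,\alpha)=(h'-h)(w)\,\ell_5\alpha,\qquad 2H_{-1}(w,\beta)=-(h+h')(w)\,\ell_{-1}\beta.
\]
The left-hand sides are symmetric and the $\ell_j$ have rank 2, so $h=h'=0$ and $H_5=0$. Here $h=-2f_1-f_3-f_9+2f_5+f_4$. Multiplying the indices by powers of 3 we obtain a circulant system. It is invertible, because $-2-x-x^2+2x^3+x^4$ vanishes at no fifth root of unity. Thus $\phi=0$, and $\psi_j=0$ for $j\neq0$.

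(a) If $k$ is odd then $f=0$ by parity. Otherwise differentiate \eqref{even} at $w=0$ and let only three non-repeated $y_i$ be nonzero. We find that $df$ is additive, so $f=0$ or $k=2$. Hence we may assume $f=0$. The case $p=11$, $k=1$ is covered by (b). In the other cases we differentiate \eqref{even} again, with $y_a$ arbitrary and, if $p=11$, with $y_b=0$. We get $\psi_a=0$.

In both cases we are reduced to $\phi=0$, with $\psi$ a multiple of $\delta_0$ in every frame. Therefore $\psi=0$.
\end{proof}

\begin{pro}\label{rigid}
Suppose that at a general point of $X_p$ the $\ell_j$, $j\neq0$, are surjective and
\begin{equation}\label{hyp}
\phi_{0j}=0\quad\text{for all } j\neq0,\ k\geq2,\ (\phi,\psi)\in\T_k.
\end{equation}
Then a general point of $X_p$ is determined by the $GL(T)\times GL(U)$-orbit of the pair formed by $\ell$ and the class of $\Theta^{(1)}$ modulo trivial elements.
\end{pro}
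\begin{proof}
Apply \eqref{hyp} in all frames. For odd $k$ it gives $\phi=0$. For even $k$ it gives $\phi=f\cdot id$, by Lemma~\ref{scalar}. So $\T_k$ consists of trivial elements for $k\geq2$, by Lemma~\ref{diag}. By induction on $k$, two theta matrices with the same data coincide after linear changes of $T$ and $V$ and multiplication by the exponential of a quadratic form.

For general $A$ the system $|L|$ has no fixed component, so $L^2$ is very ample (\cite{LB}, Theorem~4.5.5). Thus the two polarized threefolds have the same image, with the same origin, in $\mathbb P(V\ot W)$. The level structure is recovered from the action of the Heisenberg group on $W$.
\end{proof}

\section{Polarizations of type $(1,1,13)$}\label{s3}

Here $U=\C$. For $(\phi,\psi)\in\T_1$ we put
\[
L_m=\ell_{2^m},\quad Z_m=\phi_{0,2^m},\quad A_m=\phi_{2^{m+1},2^m},\quad E_m=\phi_{2^{m-1},2^m}.
\]
These elements of $T^*$ change sign under $m\mapsto m+6$. Every relation among them remains true when all indices are shifted. Fix a volume form $[\ ,\ ,\ ]$ on $T^*$, in which we abbreviate $L_m$ by $m$. Let $\omega_m=L_m\wedge L_{m+3}$, considered as a linear form on $T^*$; it has period 3 in $m$. Put
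\[
c_m=\omega_{m-1}(L_m),\qquad d_m=\omega_{m+1}(L_m),\qquad z_{m+1}=\omega_{m-1}(Z_m)/c_m,
\]
and $a_m=\omega_m(A_m)$, $b_m=\omega_m(E_m)$.

\begin{block}\label{rel13}
Let $(i;a,b)=\phi_{ia}\ot\ell_b-\ell_a\ot\phi_{ib}$. Apply \eqref{e9} with $T$-components $(-\alpha,\alpha,-\beta,\beta,0,\dots,0)$ and take the part bilinear in $\alpha,\beta$.

For the $\F_{13}$-components $(0,0,7,7,1,-1,5,4,3)$, the only terms omitting fewer than two classes are
\begin{gather*}
\pi_0=\pi_1=(0,1,1,2,-2,-3,-5,6),\\
\pi_7=(4,4,5,5,6,2,1,-3),\qquad \pi_8=(3,3,4,4,5,1,0,-2).
\end{gather*}
They give $(4;2,1)+(0;4,5)-(6;3,4)=0$. For $(3,3,5,5,-2,-3,6,8,1)$ the relevant terms are
\begin{gather*}
\pi_0=\pi_1=(-4,0,0,-1,-3,2,6,5),\qquad \pi_6=(-1,-1,3,3,2,0,-4,-5),\\
\pi_7=(1,1,5,5,4,2,-6,-3),\qquad \pi_8=(-6,-6,-2,-2,-3,-5,0,4).
\end{gather*}
They give $q=(6;1,3)+(0;1,5)-(1;6,2)$. Here $q$ is, up to sign, the Hessian of $\psi_0$; it is symmetric and unchanged by shifts. In our notation the two relations read
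\begin{align}
L_2\ot Z_3&=Z_2\ot L_3-A_1\ot L_0+A_4\ot L_2+L_1\ot\phi_{4,1}-L_4\ot\phi_{6,4},\label{R1}\\
q&=E_0\ot L_4+L_0\ot(Z_3-A_4)-Z_0\ot L_3-A_5\ot L_1+L_5\ot E_1.\label{R0}
\end{align}
Comparing \eqref{R0} with the transpose of its shift by one, we get
\begin{multline}\label{R2}
E_0\ot L_4+E_2\ot L_0-L_0\ot A_4-L_2\ot A_0\\
=Z_0\ot L_3-L_0\ot Z_3+Z_4\ot L_1-L_4\ot Z_1.
\end{multline}
Suppose all $c_m\neq0$. Applying $\omega_1$ to the first factor of \eqref{R1} and shifting gives the first formula below. Applying $\omega_{m-1}$ to it gives the second.
\begin{equation}\label{Z}
Z_m=z_mL_m+\frac{a_{m+4}L_{m+3}+a_{m+1}L_{m+5}}{c_{m+5}},\qquad
\frac{a_{m+4}}{c_{m+5}}=\frac{c_m}{c_{m+3}}(z_{m+1}-z_m).
\end{equation}
In particular $Z$ is determined by $z_0,\dots,z_5$.
\end{block}

\begin{lem}\label{deg13}
At a general point of $X_{13}$ the vectors $e_0,\dots,e_6$ are independent and $c_md_m\neq0$. For $(\phi,\psi)=\Theta^{(1)}$ one has $z_{m+3}\neq z_m$, and $\phi(\delta_0),\dots,\phi(\delta_6),\ell$ are independent. The image of $(L_0,\dots,L_5):T\to\C^6$ defines a generically finite map $X_{13}\dashrightarrow Gr(3,6)$.
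\end{lem}
\begin{proof}
Take $M=\{k\in\Z^3:\sum k_i\text{ even}\}$, $\chi(k)=k_1+3k_2+9k_3$ and $\tau=\tau_0+it|k|^2$ with $t\to\infty$. The twelve roots map bijectively onto $\F_{13}^*$; let $r_j$ be the root over $j$. Seven cosets of $2M$ have shortest vectors $0,\pm r_1,\dots,\pm r_6$, so the $e_j$ are independent. The eighth coset contains the vectors of norm 4. The next vectors have norm 8 in $2M$, norm 6 in the cosets of the roots, and norm 12 in the eighth coset.

Put $[k]=\e(\tau(k)/4)$, $y=(3,-1,0)$ and $o=(2,2,2)$. Row reduction gives $\phi_{jj}\to r_j$, $\phi_{ij}\to0$ for $j\neq\pm i$, and the leading terms
\begin{gather*}
\ell_2\sim[2,0,0]\,y,\qquad \ell_3\sim-\alpha o-\beta y,\\
\phi_{0,2}\sim[0,2,2]\,(y-o),\qquad \phi_{0,4}\sim-[2,-2,0]\,y,
\end{gather*}
where
\[
\alpha=\frac{[0,0,2][1,2,1]}{[1,0,-1]},\qquad \beta=\frac{[0,2,0][2,-1,-1]}{[0,-1,1]}.
\]
The others follow by cyclic permutation of the coordinates, which multiplies the indices by 3. The three permutations of $y$ are independent and have sum $o$. Hence $c_md_m\neq0$.

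After rescaling, the limits of the $\phi(\delta_i)$ and of $\ell$ are independent. Indeed, in a linear relation the component $j=4$ kills the coefficient of $\phi(\delta_0)$, and then $j=2$ kills that of $\ell$.

By definition $z_2\sim[0,2,2]/[2,0,0]$, so the leading term of $z_4$ is also a monomial. By \eqref{Z}, $z_1\sim(1+\beta/\alpha)z_2$. Thus $z_1\neq z_4$.

Finally let $x_{ij}=\e(\tau_{ij})$ and $\Pi=x_{12}x_{13}x_{23}$. The coordinates of $-\ell_3$ in the basis $\ell_2,\ell_6,\ell_5$ have leading terms
\[
x_{22}x_{33}\Pi/x_{11}+x_{22}x_{23}^2/\Pi,\qquad x_{33}\Pi,\qquad x_{22}\Pi.
\]
Together with their cyclic permutations they generate a field of transcendence degree 6.
\end{proof}

\begin{lem}\label{lagr}
One has $\omega_0+\omega_1+\omega_2=0$. Hence $X_{13}$ dominates $LG(3,6)$.
\end{lem}
\begin{proof}
Take $(\phi,\psi)=\Theta^{(1)}$ and put $s=z_3-z_0\neq0$. Evaluating \eqref{R2} on $(\omega_0,\omega_0)$ and shifting by one gives $b_1=d_3a_1/c_5-c_2s$. Apply $\omega_1$ to the second factor of \eqref{R0}, and substitute this value and \eqref{Z}. We obtain
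\[
q(\,\cdot\,,\omega_1)=s(d_3L_0-c_2L_5)-\frac{a_1d_0}{c_2}L_0-\frac{a_4d_3}{c_5}L_3.
\]
The shift by three preserves the left-hand side and interchanges the last two terms. Therefore $d_3L_0-c_2L_5=d_0L_3-c_5L_2$. This says that the contraction of $\omega_0+\omega_1+\omega_2$ with $\omega_1$ vanishes, i.e.\ that the sum is proportional to $\omega_1$. By shifting it is also proportional to $\omega_2$, so it is zero. The last assertion follows from Lemma~\ref{deg13}, since $LG(3,6)$ is irreducible of dimension 6.
\end{proof}

\begin{pro}\label{T13}
At a general point of $X_{13}$ condition \eqref{hyp} holds, and $\T_1$ is spanned by $\Theta^{(1)}$ and the trivial elements.
\end{pro}
\begin{proof}
Let $k\geq2$. In the derivation of \eqref{R1} add $(2,2,5,5,-1,-1,-4,-4,-4)w$ to the $T$-components. Each $\phi_{ij}$ in \eqref{R1} is then replaced by its differential at the corresponding argument. This argument is 0 for $Z_2,A_1,A_4$ and is $\pm6w$ for $Z_3$. Applying $\omega_1$ to the first factor gives $d\phi_{0,8}(w)=0$. This proves \eqref{hyp}.

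Now let $k=1$. Evaluating \eqref{R2} on $(L_0\wedge L_2,L_0\wedge L_4)$ gives
\begin{equation}\label{Z2}
[0,2,Z_0][0,4,3]+[0,2,Z_4][0,4,1]=[0,2,4][0,4,Z_1].
\end{equation}
By \eqref{Z}, this equation and its shifts form a linear system for $z_0,\dots,z_5$. We claim that its rank is at least 4. By Lemma~\ref{lagr} it suffices to check this at one point of $LG(3,6)$ with all $c_m\neq0$.

Take a basis $f_0,f_1,o$ of $T^*$, put $f_2=-f_0-f_1$, and let
\[
L_m=f_m+ho,\qquad L_{m+3}=f_m+(h+1)o\qquad(m=0,1,2).
\]
The $\omega_m$ and $c_m$ do not depend on $h$, whereas $[0,2,4]$ is a nonconstant linear function of $h$. Equation \eqref{Z2} becomes $[0,4,1][0,2,4](z_5-z_1)=\lambda(z)$, with $\lambda$ independent of $h$. The same holds for its shifts. For $h\to\infty$ the system tends to $z_{m+2}=z_m$, which has rank 4. This proves the claim.

Let $\eta$ be the first component of $\Theta^{(1)}$. By the claim, $\phi(g\delta_0)$ is a combination of $\eta(g\delta_0)$ and $\ell$ for every $g\in G$. By Lemma~\ref{deg13}, $\eta$ is injective modulo $\ell$. So Lemma~\ref{scalar} gives $\phi=c\eta$ modulo a trivial element, and Lemma~\ref{diag}(a) completes the proof.
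\end{proof}

\section{Polarizations of type $(1,1,11)$}\label{s4}

Here $\dim U=2$. We put $L_m=\ell_{3^m}$, $m\in\Z/5$, and again all indices may be shifted. Fix volume forms on $T$ and $U$, and write $\alt F(\alpha,\beta)=F(\alpha,\beta)-F(\beta,\alpha)$. Define elements of $\wedge^2T^*=T$ by
\[
P_m=L_m\alpha\wedge L_m\beta,\qquad P_{mn}=\alt(L_m\alpha\wedge L_n\beta).
\]
Thus $L_mP_m=0$. We put $u_{mn}=L_mP_n$.

\begin{lem}\label{deg11}
At a general point of $X_{11}$ the vectors $e_0,\dots,e_5$ are independent, and so are any three of the $P_m$.
\end{lem}
\begin{proof}
Take the Fourier transform of the cubical limit of type $(n_1,n_2,n_3)=(1,2,4)$. Its rows are the squarefree monomials in $c_i=\zeta^{jn_i}\e(z_i)+\zeta^{-jn_i}\e(-z_i)$. At $z=0$ they span the polynomials of degree $\leq7$ in $\zeta^j+\zeta^{-j}$. So the rank is 6, and the kernel is spanned by
\[
c_2c_3-c_1c_3+c_1c_2-c_1-c_2,\qquad c_1c_2c_3-c_1c_3-c_1-c_3.
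\]
Put $S_j=\zeta^j-\zeta^{-j}$. In the basis $(-2,1,0),(0,-2,1),(1,1,2)$ of $T^*$ we find
\[
\ell_j=\begin{pmatrix}S_j-S_{3j}&S_{2j}-S_{3j}&-S_{5j}\\ S_j-S_{3j}+S_{5j}&S_j&-S_{4j}\end{pmatrix}.
\]
Reduce modulo 23, with $\zeta\mapsto2$. Then $P_0,\dots,P_3$ become $(-4,-8,5)$, $(-7,-2,-4)$, $(-4,-4,-7)$, $(10,11,-4)$. Hence $\det(P_0,P_1,P_2)\equiv4$ and $\det(P_0,P_1,P_3)\equiv5$. Every triple is a shift of one of these two.
\end{proof}

\begin{block}\label{rel11}
Let $a,b,c\in\F_p\times T$ and take
\[
6t=(-2a,-2a,-2a,\ a+3b,\ a-3b,\ 6c-2a,\ a+3b-6c,\ a-3b-6c,\ 6c+4a).
\]
Add $\alpha,\beta,-\alpha-\beta$ to $t_0,t_1,t_2$ and take the quadratic part of \eqref{e9}. The terms $l=3,4$ vanish to third order, and the terms $l=5,6,7$ vanish identically. What remains is
\begin{multline}\label{K}
\Delta(c,c_\alpha,c_\beta,c+a+b,c+a-b,3c,c-a-b,c-a+b)\\
+\alt\Delta(a,a_\alpha,b,b_\beta,2c-a,2c-b,2c+b,2c+a)=0,
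\end{multline}
where a subscript denotes a derivative of the column.

At $(a,b,c)=(3,9,1)$ this gives $P_0+P_{12}=0$. Polarizing the identity $L_mP_m=0$ and using this relation, we obtain
\begin{equation}\label{uu}
u_{m+1,m}=u_{m+2,m+1},\qquad u_{m+1,m+2}=u_{m+2,m},\qquad L_1P_{02}=u_{24}.
\end{equation}

For $(\phi,\psi)\in\T_1$ put $Z_m=\phi_{0,3^m}$ and $Y_m=\phi_{1,3^m}$. Consider the maps $C_m=(Z_m,L_m)$ and $D_m=(Y_m,L_m)$ from $T$ to $\C\oplus U$. Both terms of \eqref{K} vanish for $a=w-2c$, $b=w+2c$. Differentiate there with respect to $b$, in the direction $\gamma$. The values $(c,w)=(3,7)$ and $(1,7)$ give
\begin{align}
\det(D_1\alpha,D_1\beta,D_2\gamma)&=\pm\alt\det(C_0\alpha,C_2\beta,C_4\gamma),\label{K1}\\
\det(C_0\alpha,C_0\beta,C_1\gamma)&=\pm\alt\det(D_3\alpha,D_2\beta,D_4\gamma).\label{K2}
\end{align}
\end{block}

Let $\mathcal Y\subset Gr(3,5)$ be the closure of the set of configurations $(P_m)$ modulo $GL(T)$ which come from general points of $X_{11}$.

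\begin{lem}\label{base}
The configuration $(P_m)$ determines $\ell$ up to $GL(U)$, and a representative $\ell$ exists over $\C(\mathcal Y)$. One has $\dim\mathcal Y\leq5$, and in case of equality $\mathcal Y\times\mathbb P^1$ is rational.
\end{lem}
\begin{proof}
For $\lambda\in U^*$ put $\xi_m=\lambda\circ L_m$. By \eqref{uu} there are numbers $\kappa,x_m$ with
\[
\xi_mP_m=0,\qquad \xi_{m+1}P_m=\kappa,\qquad \xi_{m+1}P_{m+2}=\xi_{m+2}P_m=x_m.
\]
For given $(P_m)$ these are linear conditions on $(\xi_m)$. The numbers $\kappa,x_m$ determine $\xi_{m+2}$, and hence $x_{m+1}$. So the solution space has dimension at most 2 and equals $U^*$. This proves the first assertion.

The pairs $(P,\xi)$ with $\kappa=1$, modulo $GL(T)$, form a variety $\mathcal Y'$ birational to $\mathcal Y\times\mathbb P^1$. For general $\xi$ any three $\xi_m$ are independent. Indeed this holds for $\kappa=0$, when the $\xi_m$ are the sides of the pentagon $(P_m)$. Let $[ijk]=\det(\xi_i,\xi_j,\xi_k)$. Evaluating the linear relation among $\xi_0,\dots,\xi_3$ on $P_1$ gives
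\[
[123]\,x_4-[012]\,x_1=-[013].
\]
This equation and its shifts form a system of rank 4 for the $x_m$. It is solvable if and only if
\begin{equation}\label{GM}
[340][013]+[401][124]+[012][230]+[123][341]+[234][402]=0.
\end{equation}
Since $\xi$ and $x$ determine $P$, the variety $\mathcal Y'$ embeds birationally into a bundle of affine lines over this quadric section of $Gr(3,5)$. (Compare the fivefold with $PSL_2(\F_{11})$-symmetry in \cite{DM}.)

Take $\xi_0,\xi_2,\xi_3$ as a basis, and let $s,t$ be the $\xi_2$-coordinates of $\xi_1,\xi_4$. The left-hand side of \eqref{GM} is $\pm st$ plus terms of degree at most one in $(s,t)$. So every component of \eqref{GM} in this chart is a rational fivefold, and the lemma follows.
\end{proof}

\begin{pro}\label{T11}
At a general point of $X_{11}$ condition \eqref{hyp} holds, and $\T_1$ has dimension at most 2 modulo trivial elements.
\end{pro}
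\begin{proof}
\emph{Step 1.} For $u\in U$ put $L_m^u=L_m(\cdot)\wedge u\in T^*$. If $u\neq0$ this is a line through $P_m$ in $\mathbb P(T)$. For $u=u_{mn}$ it is the line $P_mP_n$.

Regard both sides of \eqref{K1} as vectors of $\wedge^2T^*=T$. The left-hand side is $adj(D_1)D_2\gamma$. Up to sign, the right-hand side is $Z_4(\gamma)P_{02}+J$, where $J=Z_0\wedge L_2^u+Z_2\wedge L_0^u$ and $u=L_4\gamma$. Applying $L_1$ and using \eqref{uu} we get
\[
Z_4(\gamma)L_2P_4+L_1J=c\,L_2\gamma
\]
for a constant $c$. Taking $\gamma=P_4$ gives $c=Z_4(P_4)$. Hence $L_1J=\pm L_2(Z_4\wedge L_4^u)$, that is,
\begin{equation}\label{G}
\det(L_1^v,Z_0,L_2^u)+\det(L_1^v,Z_2,L_0^u)=\pm\det(L_2^v,Z_4,L_4^u)\qquad(u,v\in U).
\end{equation}

\emph{Step 2.} Using \eqref{uu} we draw three conclusions.
\begin{itemize}
\item[(i)] If $Z_0=0$, take $(v,u)=(u_{24},u_{42})$. Then $Z_2$ vanishes at $Q_1=L_1^{u_{24}}\cap L_0^{u_{42}}$.
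\item[(ii)] If $Z_0=0$, take $(v,u)=(u_{40},u_{04})=(u_{03},u_{21})$ in the shift of \eqref{G} by three. Then $Z_2$ vanishes at $Q_2=P_0P_3\cap P_1P_2$.
\item[(iii)] If $Z_4=0$, take $(v,u)=(u_{12},u_{21})=(u_{12},u_{04})$. Then $Z_2$ vanishes at $Q_3=P_0P_4\cap P_1P_2$.
\end{itemize}
We claim that the $Q_i$ are not collinear. Clearly $Q_2\neq Q_3$. The line $L_1^{u_{24}}$ meets $P_1P_2$ only at $P_1$, since $u_{24}$ is not proportional to $u_{20}=u_{12}$. Suppose that $L_0^{u_{42}}$ passed through $P_1$ at the general point. Then $u_{42}$ and $u_{01}=u_{14}$ would be proportional. By shifting, all the $u_{m+2,m}$ would be proportional. This is false for $u_{20}$ and $u_{31}=u_{23}$, and the claim follows.

\emph{Step 3.} Let $k\geq2$ and allow $c,w$ in (\ref{rel11}) to have nonzero $T$-components. Then \eqref{G} holds with $Z_0,Z_2,Z_4$ replaced by their differentials at the $T$-components of $\pm(w-2c),\pm(w+2c),\pm w$. If one of these three arguments is zero, either of the others may still be chosen arbitrarily. So (i)--(iii) show that $dZ_2$ vanishes identically at $Q_1,Q_2,Q_3$. This proves \eqref{hyp}.

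\emph{Step 4.} Let $k=1$. The right-hand side of \eqref{G} vanishes for all $u,v$ only if $Z_4=0$. Hence $Z_0$ and $Z_2$ determine all the $Z_m$. By (i) and (ii) the possible $Z$ form a space of dimension at most 4, in which the trivial ones have dimension 2. It remains to show that an element with $Z=0$ is trivial.

In this case \eqref{K1} gives $\det D_1=0$. After subtracting a trivial element we have $Y_1=0$, and then \eqref{K1} gives $Y_2=0$. Putting $\alpha=P_2$ in \eqref{K2} we get $Y_3(P_2)L_4\gamma=Y_4(\gamma)u_{32}$. Since $L_4$ has rank 2, $Y_4=0$. Now \eqref{K2} says that $Y_3(\alpha)L_2\beta$ is symmetric, so $Y_3=0$. By shifting we may assume $\phi_{ij}=0$ for all $j\neq\pm i$, and Lemma~\ref{diag}(b) applies.
\end{proof}

\section{Pluricanonical forms}\label{s5}

From now on $p\geq17$. We denote by $d\tau$ the standard volume form of $\mathfrak H_3$.

\begin{block}\label{minors}
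For a set $I$ of eight classes let $\Delta_I=\det(e_j)_{j\in I}$. These are modular forms of weight 4 for $\Gamma^{lev}$, and $\Gamma$ preserves their span. Their Fourier terms are $\e(\tr R\tau)$ with $R=\frac14\sum k_i\,{}^tk_i$, where the $k_i$ represent $M/2M$ and the $\chi(k_i)$ represent $I$. These \emph{exponents} $R$ are half-integral and positive definite. So the $\Delta_I$ are cusp forms.

Let $M=\Z^3$ with coordinates $(j,y_1,y_2)$, and let $\chi=j$. For a set $A$ of four nonnegative integers put
\[
D_A=\det\Bigl(\sum_{y\equiv\sigma}\e(\tau(j,y)/4)\Bigr)_{\sigma\in(\Z/2)^2,\ j\in A}.
\]
By Laplace expansion, $\Delta_I$ is a sum of nonzero multiples of the products $D_AD_B$, where $A$ consists of even integers, $B$ of odd integers, and $A\cup B$ represents $I$.

Let $\mathrm{Im}\,\tau$ tend to infinity along $N^2j^2+N(y_1-\gamma_1j)^2+(y_2-\gamma_2j)^2$, with $N\gg0$. In the absence of ties, $D_A$ has a single dominant term. The two $j$ for which $\gamma_1j$ is farthest from $2\Z$ receive an odd $y_1$. Within each of the two resulting pairs, the $j$ for which $\gamma_2j$ is farther from $2\Z$ receives an odd $y_2$. Each $y_i$ is the integer of the required parity nearest to $\gamma_ij$. In particular $D_A\neq0$.
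\end{block}

\begin{pro}\label{finite}
The quotients $\Delta_I/\Delta_J$ generate a field of transcendence degree 6.
\end{pro}
\begin{proof}
Take $\gamma_1=0.19$ and $\gamma_2=0.3$. The dominant term for $I=\{0,\dots,7\}$ is given by
\[
(0,0,0),\ (1,0,0),\ (2,0,1),\ (3,0,1),\ (4,1,1),\ (5,1,1),\ (6,1,2),\ (7,1,2).
\]
Replace one of $0,2,4,6$ by 8, or one of $1,3$ by 9. For every $p\geq17$ this changes just one vector:
\begin{gather*}
(0,0,0)\to(8,2,2),\qquad(2,0,1)\to(8,2,3),\qquad(4,1,1)\to(8,1,3),\\
(6,1,2)\to(8,1,2),\qquad(1,0,0)\to(9,2,2),\qquad(3,0,1)\to(9,2,3).
\end{gather*}
Let $c$ be a quadratic form with equal values on the two members of each pair. Then $(1,0,0)$ is $c$-orthogonal to $(8,2,2)$, $(6,2,2)$ and $(7,1,2)$, so $c$ depends only on $y$. The remaining conditions $c(2,2)=0$, $c(2,3)=c(0,1)$ and $c(1,3)=c(1,1)$ give $c=0$. Hence the dominant monomials of the six quotients are multiplicatively independent.
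\end{proof}

Call a symmetric form $N\geq0$ on $M$ \emph{admissible} if $N\neq0$ and $N(M,M_0)\subset\Z$. The latter means that $\tau\mapsto\tau+N$ belongs to $\Gamma$.

\begin{lem}\label{extend}
Let $F$ be a modular form of weight $4m$ for $\Gamma$. Suppose that

{\rm(i)} $\tr RN>m-1$ for every exponent $R$ of $F$ and every admissible $N$;

{\rm(ii)} $F$ vanishes to order at least $2m$ at the points of $\mathfrak H_3$ where $A$ is a polarized product of a curve and a surface.

\noindent
Then $F\,(d\tau)^m$ is regular on a smooth projective model of $\A_3(1,1,p)$.
\end{lem}
\begin{proof}
Let $t$ be a local equation of a prime divisor of the model, at a general point. The periods have a quasi-unipotent local monodromy $\gamma\in\Gamma$, defined up to sign. If $\gamma=\pm1$ they extend holomorphically and there is nothing to prove.

After a substitution $t=s^n$ the Hodge bundle has its canonical extension $\mathcal E$ \cite{Sc}. The form $F$ is a holomorphic section of $(\det\mathcal E)^{4m}$. The Kodaira--Spencer map $S^2\mathcal E\to\Omega^1(\log s)$ is holomorphic and equivariant for the deck group. Choose a basis of $\mathcal E$ whose members transform like $t^{\alpha_i}$. The eigenvalues of $\gamma$ are then $\e(\pm\alpha_i)$. The image of the product of two basis vectors is divisible by $t^{\{\alpha_i+\alpha_j\}}$, where braces denote the fractional part. So, as a logarithmic form, $F(d\tau)^m$ vanishes to order at least
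\[
m\rho+\mathrm{ord}_tF,\qquad \rho=\sum_{i\leq j}\{\alpha_i+\alpha_j\}.
\]
We need this order to be at least $m$, and may assume $\rho<1$.

Since $\sum\{2\alpha_i\}<1$, a term $\{\alpha_i+\alpha_j\}$ is at least $1/2$ if exactly one of $\{\alpha_i\},\{\alpha_j\}$ is at least $1/2$. The number of such terms is 0 or 2, hence 0. Changing the sign of $\gamma$ we may assume $0\leq\alpha_i<1/2$. Then $\rho=4\sum\alpha_i$. The characteristic polynomial of $\gamma$ is a product of cyclotomic polynomials, so $\alpha$ is $(0,0,0)$ or a permutation of $(1/6,0,0)$. In the second case $\Lambda$ splits into invariant orthogonal summands of ranks 2 and 4, because $x^2-x+1$ and $x-1$ generate the unit ideal of $\Z[x]$. In both cases the unipotent part of $\gamma$ lies in $\Gamma$.

If this part is nontrivial, it is conjugate to the translation by an admissible $N$. By the nilpotent orbit theorem $\mathrm{ord}_tF\geq\min\tr RN$. This minimum is an integer, so it is at least $m$ by (i). If the unipotent part is trivial, the periods are holomorphic in $t^{1/6}$ and tend to a product. By (ii), $m\rho+\mathrm{ord}_tF\geq2m/3+2m/6=m$.
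\end{proof}

\begin{lem}\label{orders}
Every $\Delta_I$ vanishes to order at least 4 at the products. Let $R$ be an exponent of $\Delta_I$ and let $N$ be admissible. Then $\tr RN>1/2$ if $p\leq31$, and $\tr RN\geq1$ if $p=17,19$.
\end{lem}
\begin{proof}
At a product, $\Theta(0)$ is the tensor product of the analogous matrices of the factors. One of these has a single column, so the rank is at most 4. This gives the first assertion.

If $N$ is integral on $M$, then $\tr RN$ is a positive integer. Otherwise the kernel of $N$ lies in $M_0$. Then the $k_i$ remain distinct up to sign in $M/\ker N$, and $\det N\in\frac1p\Z$ on this quotient. In rank one we get $\tr RN\geq(0^2+\dots+7^2)/4p=35/p$.

In rank two, let $R$ induce the reduced binary form $ax^2+bxy+cy^2$. There are two vectors $k_i$ in each coset modulo 2. So $4(a+c)\geq(0+4)+2(1+5)+(2+2)=20$. If $a\geq2$ this gives $4ac-b^2\geq20$. If $a=1$, four of the vectors have first coordinate 0 and four have $\pm1$. Then $4c\geq14+6$, and $4ac-b^2\geq19$. By the inequality of the means, $\tr RN\geq\sqrt{19/p}$.

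In rank three $4\det R$ is an integer $\geq2$, and
\[
\tr RN\geq3(\det R\det N)^{1/3}\geq3(2p)^{-1/3}.
\]
For $p\leq19$ the middle term exceeds 1 unless $\det R=1/2$ and $\det N=1/p$. In that case $N^{-1}$ is integral, and
\[
\det(N^{-1}+2xR)=4x^3+bx^2+2ax+p
\]
has real roots, with $a=p\tr RN$ and $b$ integers. Newton's inequalities give $b^2\geq24a$ and $4a^2\geq3pb$. If $a<p$, they leave only $(p,a,b)=(17,16,20)$, $(19,18,21)$ and $(19,18,22)$. The three discriminants are $-176$, $-540$ and $-976$, a contradiction.
\end{proof}

\begin{block}\label{quat}
We identify $\Z^4$ with the quaternions having integer coordinates. If $x\in\Z^4$ has norm $p$, the image $\mathcal L_x$ of $x\Z^4$ in $\F_p^4$ is an isotropic plane. Its characteristic function is fixed by the generators in (\ref{transf}), so it is a $G$-invariant vector of $W^{\ot4}$.
\end{block}

\begin{pro}\label{weight2}
If $p$ is a sum of the squares of four distinct nonnegative integers, then $\A_3(1,1,p)$ is of general type.
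\end{pro}
\begin{proof}
Let $\Gamma(2)$ be the kernel of $\Gamma\to Sp_6(\F_2)$. We first construct a nonzero cusp form of weight 2 for $\Gamma(2)$.

\emph{Step 1.} Let $\Hu$ be the Hurwitz order. With the form $2\,\mathrm{Re}(a\bar b)$ it is an even lattice of level 2. Its dual is $\Hu'=\Hu(1+i)^{-1}$, and $\Hu'/\Hu=\F_4$. The orthogonal group of $\Hu'/\Hu$ is $S_3$. Let $\chi$ be the first coordinate on $M=\Z^3$. For $x$ as in (\ref{quat}) and $\mu\in\F_4^3$ put
\[
\theta_{x,\mu}=\sum_{s\in S_3}\mathrm{sgn}(s)\sum_{k}\e\Bigl(\sum_{i,j}\tau_{ij}\mathrm{Re}(k_i\bar k_j)\Bigr),
\]
where $k\in x\Hu'\times\Hu'\times\Hu'$ and $k\equiv s\mu$ modulo $\Hu$. By the theta transformation formula and (\ref{quat}), these series have weight 2, and $\Gamma$ acts on the index $\mu$ through the Weil representation of $Sp_6(\F_2)$. This action does not depend on $x$. Put $f_\mu=\theta_{x,\mu}+\theta_{\bar x,\mu}$.

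\emph{Step 2.} We show that the $f_\mu$ have no singular exponents. Using the automorphisms of $(M,M_0)$, it suffices to consider the terms with $k_3=0$ and those with $k_1=0$.

Let $k_3=0$, and write $k_1=xb(1+i)^{-1}$, $k_2=a(1+i)^{-1}$ with $a,b\in\Hu$. The exponent depends only on the norms of $a$ and $b$ and on $\mathrm{Re}(xc)$, where $c=b\bar a$. Since $x$ maps to 1 in $\F_4$, the sign is a constant times $\varepsilon(c)$. Here $\varepsilon$ vanishes on $\F_2$ and takes the values $\pm1$ on $\F_4\setminus\F_2$. So only odd norms occur, and $\varepsilon(\bar c)=-\varepsilon(c)$.

All right ideals of $\Hu$ are principal. Hence the number of factorizations $c=b\bar a$ with $b$ of given norm is 24 times the number of right ideals of that norm containing $c$. It depends only on the elementary divisors of $c$ in the rings $\Hu\ot\Z_l=M_2(\Z_l)$, $l$ odd. So it is the same for $c$ and $\bar c$. Since $\mathrm{Re}(xc)=\mathrm{Re}(\bar x\bar c)$, the contributions of $x$ and $\bar x$ cancel. The terms with $k_1=0$ vanish by the same argument with $x=1$.

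\emph{Step 3.} Let the four numbers $|x_i|$ be distinct, and take $\mu=(0,\mu_2,\mu_3)$ with $\mu_2,\mu_3$ a basis of $\F_4$. Consider the terms with $k_1$ of norm $p$. Then $k_1=xu$ or $\bar xu$ for a unit $u$. Right multiplication by $u$ acts on $\F_4$ by an even permutation, so each unit gives the same contribution. The sign of a term is, up to a constant, the sign with which the rows of the $4\times2$ matrix $(2k_2,2k_3)$ run through $(\Z/2)^2$. So these terms add up to $\pm48D_A$, with $A=\{2|x_i|\}$. Hence $f_\mu\neq0$.

\emph{Step 4.} The group $Sp_6(\F_2)$ is simple, so no element acts as $-1$ on the cusp forms of weight 2 for $\Gamma(2)$. For each involution choose a nonzero cusp form fixed by it. Let $F$ be the product of all translates of these forms, and let $n$ be the number of factors. Then $F$ has weight $2n$ for $\Gamma$.

Let $N$ be admissible. The translation by $2N$ lies in $\Gamma(2)$, so $\tr RN\geq1/2$ for the exponents of every factor. Some factor is invariant under the translation by $N$, and for it $\tr RN\geq1$. Along a locus of products, the first nonzero normal Taylor coefficient of a factor, say of order $\nu$, is an elliptic cusp form of weight $2+\nu$ and level 2. Hence $\nu\geq4$.

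Therefore $F^{2l}h$ satisfies the hypotheses of Lemma~\ref{extend}, with $m=l(n+1)$, for every modular form $h$ of weight $4l$ for $\Gamma$. The dimension of the space of such $h$ grows like $l^6$.
\end{proof}

\begin{pro}\label{exceptions}
If $p\in\Sigma$, then $\A_3(1,1,p)$ has a nonzero regular bicanonical form on a smooth projective model. If moreover $p\geq37$, it has a nonzero canonical form.
\end{pro}
\begin{proof}
For $x$ as in (\ref{quat}) consider the sums over $v\in\mathcal L_x$
\[
\Phi_x=\sum e_{v_0}\wedge e_{v_1}\wedge e_{v_2}\wedge e_{v_3},\qquad
\Psi^1_x=\sum(e_{v_0}\wedge e_{v_1})\ot(e_{v_2}\wedge e_{v_3}).
\]
Define $\Psi^2_x$ and $\Psi^3_x$ similarly, pairing $v_0$ with $v_2$ and with $v_3$. By (\ref{quat}), $\Phi_x\wedge\Phi_x$ is a $\Gamma$-invariant linear combination of the $\Delta_I$. Likewise $(\Phi_{x'}\ot\Phi_x)\Psi\Psi$ is an invariant quadratic polynomial in the $\Delta_I$, for every combination $\Psi$ of the $\Psi_x^i$. The first defines a regular canonical form (\cite{Fr}, Ch.~III). For $p\leq31$ the second defines a regular bicanonical form, by Lemmas~\ref{extend} and~\ref{orders}. We have to make these forms nonzero.

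The coefficient of $\Delta_I$, or of $\Delta_I\Delta_J$, is a sum over decompositions into \emph{blocks} of four classes with sum of squares divisible by $p$. Right multiplication by $i,j,k$ changes a vector by signs and a double transposition, so we list vectors up to these operations. The vectors of norm $2p$ in $x\Z^4$ are $x(1+i),x(1+j),x(1+k)$, and those of norm $3p$ are $x(i\pm j\pm k)$.

\emph{Case 1: $p=43,47,67,73,97,103$.} Take $x=(a,a,b,c)$, where $(a,b,c)$ is respectively
\[
(1,5,4),\quad(3,5,2),\quad(5,4,1),\quad(2,7,4),\quad(6,4,3),\quad(7,2,1).
\]
The set $I=\{0,2a,b\pm c,a\pm b,a\pm c\}$ consists of eight classes. Take $M=\Z^3+\Z(\frac12,\frac12,\frac12)$ with the standard metric and $\chi=(2a,b+c,b-c)$. In the corresponding limit $\Delta_I$ is the only nonzero minor. The sum of the squares in $I$ is $4p$ and $x$ has a repeated entry, so both blocks have norm $2p$. The vectors of this norm are
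\[
(0,2a,b+c,c-b),\quad(a-b,a-c,a+b,a+c),\quad(a-c,a+b,b-a,a+c).
\]
Up to signs, the last two differ by an even permutation. Hence $\Phi_x\wedge\Phi_x\neq0$.

\emph{Case 2: $p=37$.} Take $x=(-4,2,1,4)$, so that $\mathcal L_x$ is given by $v_0=8v_2-3v_3$, $v_1=-3v_2-8v_3$. In the cubical limit of type $(1,3,8)$, exactly four terms of the determinant have sum of squares divisible by 37. They assign to the rows the classes $0,1,3,8$, followed by
\[
(2,7,5,12),\qquad(4,9,5,10),\qquad(4,7,11,6),\qquad(2,9,11,4).
\]
In each term one block must have norm at most $4p$, and the only such block occurring in $\Phi_x$ is $(0,1,3,8)$. It occurs once. Up to signs, the complementary blocks occur as
\[
(12,5,7,2);\quad(9,10,5,4),\,(10,5,9,4);\quad(6,11,7,4);\quad(2,9,11,4),\,(9,11,2,4).
\]
All six are even permutations of the quadruples above, so $\Phi_x\wedge\Phi_x\neq0$.

In the two remaining cases we use the following table, where vectors are written as words in the absolute values of their entries.
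\[
\begin{array}{c|c|c|c}
p&x&\text{norm }2p&\text{norm }3p\\ \hline
23&3312&0631,\ 2145,\ 1425&6225,\ 2081,\ 4641,\ 0427\\
31&1125&0273,\ 1436,\ 4316&8250,\ 2672,\ 4832,\ 6454\\
31&3332&0651,\ 0165,\ 1605&8423,\ 4283,\ 2843,\ 2229
\end{array}
\]
A decomposition now consists of a block in $I$, a block in $J$, and two blocks $(ab|cd)$ with $a,b\in I$ and $c,d\in J$.

\emph{Case 3: $p=23$.} Take $x=x'=3312$ and the cubical limit of type $(1,2,6)$. Its nonzero minors contain $0,1,2,3,6,9$, one of $4,8$ and one of $5,7$. The only pair with total sum of squares divisible by 23 is $I=01234569$, $J=01234679$. Its decompositions are
\begin{gather*}
0136,\ 0136,\ (29|27),\ (45|49);\\
1245,\ 0247,\ (03|16),\ (69|39);\qquad 1245,\ 0247,\ (06|13),\ (39|69).
\end{gather*}
Up to signs and order, the blocks with a repeated entry are multiples of $(31|32)$. So their coefficients in $\Psi$ are $\pm\lambda(\Psi)$ for one linear form $\lambda$, with $\lambda(\Psi^1_x)=0$ and $\lambda(\Psi^2_x)\neq0$. By the table, $1245$ and $0247$ have nonzero coefficients in $\Phi_x$, and $\Psi_x^1$ contains $(06|13)$ but not $(03|16)$. Thus the total coefficient is $\lambda(c\lambda+\mu)$, with a linear form $\mu$ such that $\mu(\Psi_x^1)\neq0$. It is nonzero for general $\Psi$.

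\emph{Case 4: $p=31$.} Take $x=1125$, $x'=3332$ and $\Psi=\Psi^3_x$. In the expansion (\ref{minors}) consider the terms with $\sum j^2=372$. They are multiples of
\begin{gather*}
D_{0248}D_{2468}D_{1357}^2,\qquad D_{0248}D_{0,2,4,10}D_{1357}^2,\\
D_{0246}D_{0468}D_{1357}D_{1359},\qquad D_{0246}D_{0248}D_{1359}^2.
\end{gather*}
By the rule of (\ref{minors}), the least value of $\sum(5y_1-2j)^2$ is 28 on the first product and at least 48 on the last two. So it suffices to show that the first product occurs and the second does not.

Let $I=01234578$, $J=12345678$ and $J'=\{0,1,2,3,4,5,7,10\}$. The blocks contained in $I$ are $0237,0258,2348$. Those in $J$ are $1346,2348$, and the only one in $J'$ is $0237$. Among these only $2348$ occurs in $\Phi_{x'}$, and its coefficient is nonzero. For $I,J'$ it cannot be completed to a decomposition. For $I,J$ the other three blocks are
\[
2348,\ 0156,\ 1577;\qquad 1346,\ (05|28),\ (17|57);\qquad 0258,\ (34|16),\ (17|57).
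\]
By the table, $\Psi$ contains neither $0156$ nor $(05|28)$. The vectors of norm $4p$ in $x\Z^4$ are $2x$, $7175$ and $9335$. So each block of the last decomposition occurs exactly once, and the coefficient is nonzero.
\end{proof}

\section{Unirationality and Kodaira dimension}\label{s6}

\begin{thm}\label{main1}
The variety $X_{13}$ is birational to $LG(3,6)$. Both $X_{11}$ and $X_{13}$ are rational. For every prime $p\geq17$ the variety $X_p$ is of general type.
\end{thm}
\begin{proof}
The map $X_{13}\dashrightarrow LG(3,6)$ is dominant by Lemma~\ref{lagr}. Two general points with the same image have the same $\ell$, up to $GL(T)$. By Proposition~\ref{T13} their classes $\Theta^{(1)}$ are proportional, and by Lemma~\ref{deg13} they are nonzero. Rescaling $T$ and $U$ makes them equal. By Proposition~\ref{rigid} the two points coincide. So the map is birational, and $LG(3,6)$ is rational.

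Let $p=11$. By Lemma~\ref{base} and Proposition~\ref{T11}, the spaces $\T_1$ modulo trivial elements form a vector bundle $\mathcal E$ of rank at most 2 over an open subset of $\mathcal Y$, and $\dim\mathcal Y\leq5$. The class of $\Theta^{(1)}$ is generically nonzero, since otherwise $X_{11}\dashrightarrow\mathcal Y$ would be generically injective by Proposition~\ref{rigid}. The stabilizer of $\ell$ in $GL(T)\times GL(U)$ consists of the simultaneous rescalings. So $\Theta^{(1)}$ defines a rational map $X_{11}\dashrightarrow\mathbb P(\mathcal E)$, which is generically injective by Proposition~\ref{rigid}. Since $\dim X_{11}=6$, the bundle $\mathcal E$ has rank 2, $\dim\mathcal Y=5$, and $X_{11}$ is birational to $\mathcal Y\times\mathbb P^1$. This variety is rational by Lemma~\ref{base}.

For $p\geq17$ the forms $\Delta_I\,d\tau$ are regular on a smooth projective model of $X_p$, because the $\Delta_I$ are cusp forms of weight 4 (\cite{Fr}, Ch.~III). By Proposition~\ref{finite} the canonical map is generically finite.
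\end{proof}

\begin{thm}\label{main2}
Let $p\geq11$ be a prime. The moduli spaces $\A_3(1,1,p)$ and $\A_3(1,p,p)$ are unirational if and only if $p=11$ or $13$. For $p\geq17$ they have nonnegative Kodaira dimension, and they are of general type if moreover $p\notin\Sigma$.
\end{thm}
\begin{proof}
By \cite{BL} it suffices to consider $\A_3(1,1,p)$. For $p=11,13$ it is dominated by the rational variety $X_p$.

Let $p=17$ or $19$. By Lemmas~\ref{extend} and~\ref{orders}, every $G$-invariant homogeneous polynomial in the $\Delta_I$ defines a regular pluricanonical form. The ring generated by the $\Delta_I$ is finite over its ring of invariants. So Proposition~\ref{finite} shows that $\A_3(1,1,p)$ is of general type.

By a theorem of Pall \cite{Pa}, the positive odd integers which are not sums of the squares of four distinct nonnegative integers are the odd integers up to 19 and
\[
23,\ 25,\ 27,\ 31,\ 33,\ 37,\ 43,\ 47,\ 55,\ 67,\ 73,\ 97,\ 103.
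\]
Hence Proposition~\ref{weight2} applies to every prime $p\geq23$ outside $\Sigma$. The primes of $\Sigma$ are covered by Proposition~\ref{exceptions}.
\end{proof}

\end{document}
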